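\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title{On the Exact Minimax Risk and the Convergence Rate of Belief Propagation for Sparse Phase Synchronization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In phase synchronization, one estimates $n$ phases from noisy measurements of their differences. The smallest achievable estimation error is known when the number of measurements per phase grows with $n$. In this paper, we determine it when that number stays bounded. The measurements lie on an Erd\H{o}s--R\'enyi graph of fixed average degree $d$ and carry Gaussian noise of fixed level $\sigma$. We prove two results, which hold for every $d$ above an absolute constant and for \emph{every} $\sigma>0$. First, the minimax risk converges to a limit given by a recursion on a random tree. An $O(n\log n)$-time method, consisting of a non-backtracking power iteration followed by belief propagation, comes arbitrarily close to this limit. Thus, efficient computation costs nothing in accuracy at any noise level. Second, whenever non-trivial estimation is possible, the excess risk of the method decays linearly in the number of belief propagation rounds. Both results rest on a proof that belief propagation on the circle forgets its initialization. The proof combines an expansion that remains valid arbitrarily close to the recovery threshold with a curvature inequality for Bhattacharyya coefficients that remains valid as the noise vanishes.
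\end{abstract}

\section{Introduction}
Let $\T$ be the set of complex numbers of unit modulus. In phase synchronization~\cite{Singer}, an unknown vector $z^\star\in\T^n$ is to be estimated from measurements
\begin{equation}\label{eq:model}
C_{j\ell}=z_j^\star\bar z_\ell^\star+\sigma W_{j\ell},\qquad C_{\ell j}=\bar C_{j\ell},
\end{equation}
one for each edge $\{j,\ell\}$ of a known graph $G$. The $W_{j\ell}$ are independent standard complex normal variables. We take $G$ to be the Erd\H{o}s--R\'enyi graph with edge probability $d/n$. As the data do not determine a global phase, errors are measured by $d_2(z,z^\star)=\min_\theta\|z-e^{i\theta}z^\star\|_2$. The benchmark for any method is then the \emph{minimax risk}
\[
\cR_n=\inf_{\hat z}\sup_{z^\star\in\T^n}\frac1n\E\,d_2(\hat z,z^\star)^2
=\inf_{\hat z}\sup_{z^\star\in\T^n}\E\Big[2-\frac2n|\hat z^Hz^\star|\Big],
\]
where $\hat z$ ranges over all (possibly randomized) estimators with values in $\T^n$, whatever their cost. We ask what this risk is and whether a fast iterative method attains it.

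These questions have been studied mostly on dense graphs. On the complete graph, following the work of Bandeira et al.~\cite{BBS} and Boumal~\cite{Boumal}, Liu, Yue, and So~\cite{LYS} showed that the iterates of the generalized power method (GPM) are within a constant factor of the Cram\'er--Rao bound for $\sigma\le\sqrt n/48$. They also showed that the GPM converges linearly to the maximum likelihood estimator for $\sigma=O(n^{1/4})$, a range that Zhong and Boumal~\cite{ZB} extended to $\sigma=O(\sqrt{n/\log n})$. Gao and Zhang~\cite{GZ} found the sharp constant: if $d/\log n\to\infty$ and $d/\sigma^2\to\infty$, then $\cR_n=(1+o(1))\sigma^2/(2d)$, and the GPM attains this value. At a bounded signal-to-noise ratio, the Cram\'er--Rao bound no longer gives the answer. In that regime, Yang, Wee, and Fan~\cite{YWF} determined the optimal mean squared error on the complete graph, confirming predictions of~\cite{JMR,PWBM}.

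All of these results exploit the fact that each phase takes part in a growing number of measurements, so that the evidence about it is essentially a single Gaussian variable. This fails when $d$ is fixed. The evidence is then a random density on the circle with no finite-dimensional description. The natural algorithm is \emph{belief propagation} (BP), which has been studied for spins on the circle by the non-rigorous cavity method~\cite{Lupo}. For \emph{binary} labels, Mossel, Neeman, and Sly~\cite{MNS} proved that a suitably initialized BP is optimal at a large signal-to-noise ratio. The range was enlarged in~\cite{ACGP}, and Yu and Polyanskiy~\cite{YP} removed the restriction by an argument specific to two labels. For larger finite alphabets, Gu and Polyanskiy~\cite{GP} treat signal-to-noise ratios well above the threshold. We are not aware of such a result for phases.

Our first contribution answers both questions for all $d$ above an absolute constant and all $\sigma>0$; see Theorem~\ref{thm:main}. We show that $\cR_n$ converges, identify its limit, and give an $O(n\log n)$-time method that approaches the limit. The method has the same two stages as the one in~\cite{LYS}: a spectral initialization and a nonlinear refinement. The refinement is BP, which one may regard as a GPM that keeps a density in place of each phase.

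Our second contribution, which drives the first, concerns the convergence of BP on a random tree; see Theorem~\ref{thm:tree}. We show that above the recovery threshold, BP started from an arbitrarily weak hint merges at a linear rate with BP started from the true phases. Since $d$ is fixed before $\sigma$ is chosen, there are two difficulties. Near the threshold, the contraction factor tends to one, so an error term that is merely small in $d$ would destroy it. At small noise, the densities become arbitrarily peaked, so estimates based on their upper and lower bounds are of no use. Propositions~\ref{prop:weak} and~\ref{prop:strong} address these two regimes. We do not cover small values of $d$.

Several ideas are borrowed. Comparing exact and noisy boundary data to prove optimality is due to~\cite{MNS}. The Bhattacharyya coefficient was used as a potential for binary labels in~\cite{ACGP}, and large-degree expansions on trees were developed in~\cite{Sly,MSS}. Our initialization is the non-backtracking method of~\cite{Krz}, analyzed with the tangle-free device of~\cite{BLM}. Since the weighted version in~\cite{SM} is stated for real weights, we prove what we need directly.

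We use the following notation. Integrals over $\T$ are taken against the uniform probability measure, and $*$ denotes convolution. For a function or measure $f$ on $\T$, we put $m_k(f)=\int x^kf$. For a probability density $f$, we put
\[
V(f)=1-|m_1(f)|^2=\frac12\iint|x-x'|^2f(x)f(x').
\]
We write $X\lesssim Y$ if $X$ is at most a constant times $Y$, and $c$ denotes a positive constant that may change from line to line.

\section{Preliminaries}
In this section, we introduce the tree model that determines the minimax risk and then describe the algorithm.

Let $I_k$ be the modified Bessel functions. Let $K_\kappa(x)=e^{\kappa\Re x}/I_0(\kappa)$ be the von Mises density, and put $a_k(\kappa)=m_k(K_\kappa)=I_k(\kappa)/I_0(\kappa)$. For each edge, define
\[
\kappa_{j\ell}=\frac{2|C_{j\ell}|}{\sigma^2},\qquad y_{j\ell}=\frac{C_{j\ell}}{|C_{j\ell}|},\qquad A_{j\ell}=a_1(\kappa_{j\ell})y_{j\ell},
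\]
and set $A_{j\ell}=0$ for non-edges. Writing the Gaussian density in polar coordinates shows that $\kappa_{j\ell}$ has the law of $\kappa=2|1+\sigma W|/\sigma^2$, where $W$ is standard complex normal. It also shows that, given $\kappa_{j\ell}$, the phase error $y_{j\ell}\bar z_j^\star z_\ell^\star$ has density $K_{\kappa_{j\ell}}$. We define
\[
\eta_k=\E\,a_k(\kappa)^2,\qquad \lambda=d\eta_1 .
\]
The number $\lambda$ is the signal-to-noise ratio of the problem.

\begin{fact}\label{fact:bessel}
For $k\ge1$, we have $0<a_k\le(\kappa/2)^k/k!$ and $a_1^2/2\le a_2\le a_1^2$. Moreover, $\eta_1\ge1/(1+\sigma^2)$, and $\eta_k\ge1/4$ whenever $k\le1/(2\sigma)$.
\end{fact}
\begin{proof}
The first bound follows from the power series of $I_k$. By the product formula for Bessel functions, the coefficients of $\kappa^{2j+2}$ in $I_0I_2$ and $I_1^2$ have ratio $(j+1)/(j+2)$, which gives the second. Next, $1-\eta_1$ is the least mean squared error in estimating a uniform $x\in\T$ from $x+\sigma W$, and the best linear estimator has error $\sigma^2/(1+\sigma^2)$. Lastly, the phase $\zeta$ of $1+\sigma W$ satisfies $|\zeta-1|\le2\sigma|W|$ by~\cite[Proposition 1]{LYS}. Hence $\E a_k=1-\frac12\E|\zeta^k-1|^2\ge1-2k^2\sigma^2$.
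\end{proof}

Consider a Galton--Watson tree with root $o$ and Poisson$(d)$ offspring. Give its vertices independent uniform phases $z_v$, and give its edges measurements as in~\eqref{eq:model}. Given $\beta\in[0,1]$, attach to each vertex $v$ at depth $t$ a conditionally independent \emph{hint} $\Theta_v\in\T$ with density $\theta\mapsto1+\beta\Re(\bar\theta z_v)$. The \emph{coarse data} consist of the tree and its measurements down to depth $t$, together with the hints. The \emph{fine data} include, in addition, the phases at depth $t$. Let $\tilde f_t$ and $f_t$ be the posterior laws of $z_o$ given the coarse and fine data, respectively.

The pair $(f_t,\tilde f_t)$ has a rotation-invariant law, and $\tilde f_t$ is the conditional mean of $f_t$ given the coarse data. By the Markov property and Jensen's inequality, $\E|m_1(f_t)|$ and $\E|m_1(f_t)|^2$ are non-increasing in $t$. We can therefore define
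\begin{equation}\label{eq:limit}
\cR^\star=2-2\lim_{t\to\infty}\E|m_1(f_t)|,\qquad q=\lim_{t\to\infty}\E|m_1(f_t)|^2 .
\end{equation}
The laws of the posteriors obey the following recursion.

\begin{fact}\label{fact:bp}
Let $g=K_\kappa*f_t$ and $\tilde g=K_\kappa*\tilde f_t$, with $\kappa$ independent of $(f_t,\tilde f_t)$. Then $f_{t+1}\propto\prod_vg_v$ and $\tilde f_{t+1}\propto\prod_v\tilde g_v$, where $v$ ranges over the children of the root. Given $z_o=x$, the triples $(\kappa_{ov},g_v,\tilde g_v)$ form a Poisson process whose intensity is $d\,g(x)$ times the law of $(\kappa,g,\tilde g)$.
\end{fact}
\begin{proof}
The data in the subtree of $v$ are independent of $z_o$ and $\kappa_{ov}$. Let $f$ be the fine posterior of $z_v$ computed from them. Given these data, $\kappa_{ov}$, and $z_o=x$, the phase $y_{ov}$ has density $g_v(x)=(K_{\kappa_{ov}}*f)(\bar y_{ov}x)$. The same holds for the coarse data. Now apply Bayes' rule and rotation invariance.
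\end{proof}

The link between the tree and the graph is standard.

\begin{fact}\label{fact:local} (cf.~\cite[Chapter 2]{Hofstad})
Fix $d$ and a radius. The ball around a given vertex of $G$ converges in total variation to the corresponding ball of the tree, and each moment of its size is bounded uniformly in $n$. Consider a function of the ball and its noise variables that is bounded by a polynomial in the size of the ball. Its average over the vertices converges in probability to its mean on the tree. The same holds for directed edges $j\to\ell$, using the ball around $j$ with that edge removed.
\end{fact}

Now suppose that $\lambda>1$ and put $\mu=\sqrt{1-1/\lambda}$. On the tree, let
\[
\xi^R=\lambda^{-R}\sum A_{ov_1}A_{v_1v_2}\cdots A_{v_{R-1}v_R}z_{v_R},
\]
where the sum is over the paths from the root to depth $R$. Then $\bar z_o\xi^R$ is a martingale of mean one. It is independent of $z_o$, and its law is invariant under conjugation. Since $\E|\xi^R|^2=1+\lambda^{-1}\E|\xi^{R-1}|^2$, the sequence $\mu\xi^R$ converges in $L^2$ to some $\xi$ with $\E|\xi|^2=1$ and $\E[\bar z_o\xi]=\mu$. Define
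\[
\psi(x)=\frac{2\mu x}{\max\{1,2\mu|x|\}},\qquad \beta_\star=\E[\bar z_o\psi(\xi)].
\]
As $|\psi(x)-2\mu x|\le\mu^2|x|^2$, we have $\beta_\star\in[\mu^2,1]$. This constant depends only on $d$ and $\sigma$. Below, $N(j)$ is the set of neighbors of $j$, and updates are made for all directed edges $e=(j\to\ell)$ of $G$.

\begin{algorithm}[H]
\caption{Spectrally Initialized Belief Propagation}\label{alg}
\begin{algorithmic}[1]
\STATE input: graph $G$, measurements $C$, number of rounds $t\ge1$
\STATE draw a standard complex normal vector $w\in\mathbb C^n$ and set $b^0_{j\to\ell}\gets w_j$
\FOR{$k=1,\dots,L=\lceil2\log_\lambda n\rceil$}
\STATE $b^k_{j\to\ell}\gets\sum_{i\in N(j)\setminus\{\ell\}}A_{ji}b^{k-1}_{i\to j}$
\ENDFOR
\STATE rescale $b^L$ (if non-zero) to a vector $b$ whose entries have mean square one
\STATE draw $\Theta_e$ from the density $1+\Re(\bar\theta\psi(b_e))$ and set $p^0_e(x)\gets1+\beta_\star\Re(\bar\Theta_ex)$
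\FOR{$k=1,\dots,t-1$}
\STATE $p^k_{j\to\ell}(x)\gets$ the density proportional to $\prod_{i\in N(j)\setminus\{\ell\}}(K_{\kappa_{ji}}*p^{k-1}_{i\to j})(\bar y_{ji}x)$
\ENDFOR
\STATE compute $p^t_j$ by the same formula with $k=t$, using all $i\in N(j)$
\STATE return $z^t_j=m_1(p^t_j)/|m_1(p^t_j)|$ (a uniform phase if $m_1(p^t_j)=0$)
\end{algorithmic}
\end{algorithm}

To see the relation to the GPM, suppose that the incoming messages in line 11 were point masses at phases $z_i$. Then line 12 would return the phase of $\sum_iC_{ji}z_i$, which is the GPM update.

\section{Estimation Performance of the Algorithm}
We begin with our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that for all $d\ge d_0$ and all $\sigma>0$,
\[
\lim_{n\to\infty}\cR_n=\cR^\star,
\]
where $\cR^\star$ is given by~\eqref{eq:limit}. If $\lambda\le1$, then $\cR^\star=2$. If $\lambda>1$, then $\cR^\star\le2/\lambda$, and the output of Algorithm~\ref{alg} satisfies
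\[
\limsup_{n\to\infty}\sup_{z^\star\in\T^n}\frac1n\E\,d_2(z^t,z^\star)^2\le\cR^\star+a\rho^t
\]
for $t=1,2,\dots$, where $a>0$ and $\rho\in(0,1)$ depend only on $d$ and $\sigma$.
\end{theorem}

Theorem~\ref{thm:main} compares Algorithm~\ref{alg} with all estimators, including the maximum likelihood estimator, and loses no constant factor. The algorithm is also cheap. Lines 2--7 take $O(n\log n)$ operations. The message $p^k_e$ is a trigonometric polynomial whose degree is at most the number of non-backtracking walks of length $k$ leading into $e$, so no discretization is needed. By Fact~\ref{fact:local}, lines 8--12 take $O(n)$ operations for each fixed $t$. These counts are in expectation, with unit cost for real arithmetic, sampling, and evaluation of $a_k$.

The proof of Theorem~\ref{thm:main} uses two propositions that hold for every $d$. The first is a lower bound.

\begin{proposition}\label{prop:lower}
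We have $\liminf_{n\to\infty}\cR_n\ge\cR^\star$.
\end{proposition}
\begin{proof}
Let $z^\star$ be uniform on $\T^n$, let $\hat z$ be any estimator, and put $S=\hat z^Hz^\star/n$. Fix $\delta>0$ and $t\ge1$. The map $\phi(s)=\bar s/\max\{|s|,\delta\}$ is $\delta^{-1}$-Lipschitz, and $|S|\le\delta+\Re(\phi(S)S)$. Let $U_j$ be the set of vertices at distance less than $t$ from $j$. Let $S_j$ be $S$ with the terms indexed by $U_j$ omitted. Then
\[
\E|S|\le\delta+\frac1n\sum_{j=1}^n\Big(\E\,\Re\big(\phi(S_j)\overline{\hat z_j}z_j^\star\big)+\frac{\E|U_j|}{n\delta}\Big).
\]
Condition on $G$, $C$, the internal randomness of $\hat z$, and the phases outside $U_j$. This fixes $\phi(S_j)\overline{\hat z_j}$, which has modulus at most one. If the ball of radius $t$ around $j$ is a tree, then the conditional law of $z_j^\star$ is the fine posterior on that tree. By Fact~\ref{fact:local}, $\E|S|\le\delta+\E|m_1(f_t)|+o(1)$, uniformly in $\hat z$. Now let $\delta\to0$ and $t\to\infty$.
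\end{proof}

The second proposition says that the spectral stage computes a local statistic of the true phases, up to a global phase. For $e=(j\to\ell)$, define $\xi^R_e$ as we defined $\xi^R$, summing over the self-avoiding paths in $G$ that start at $j$ and avoid $\ell$. For a vertex $v$, define $\xi^R_v$ using all self-avoiding paths that start at $v$.

\begin{proposition}\label{prop:init}
Suppose that $\lambda>1$ and $z^\star=\mathbf 1$. Then, for every $\delta>0$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\Pr\Big(\min_\theta\frac1n\sum_e|b_e-e^{i\theta}\mu\xi_e^R|^2>\delta\Big)=0 .
\]
\end{proposition}
\begin{proof}
Constants in this proof may depend on $d$ and $\sigma$. For a non-backtracking walk $\gamma=(\gamma_{-1},\gamma_0,\dots,\gamma_L)$ in the complete graph, let
\[
A_\gamma=\mathbf 1\{\gamma_{-1}\gamma_0\in G\}\prod_{i=1}^LA_{\gamma_{i-1}\gamma_i}.
\]
Then $b^L$ is proportional to $Mw$, where $M_{j\to\ell,v}=n\lambda^{-L}\sum A_\gamma$ and the sum is over walks with $(\gamma_{-1},\gamma_0,\gamma_L)=(\ell,j,v)$. For self-avoiding $\gamma$, let $A^\circ_\gamma$ be obtained by replacing the factors with $R<i\le L-R$ by their mean $\lambda/n$. Write $M=M_0+M_1+M_2$. Here $M_0$ collects the terms $A^\circ_\gamma$, $M_1$ collects the terms $A_\gamma-A^\circ_\gamma$, and $M_2$ collects the walks that are not self-avoiding.

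Let $P$ be the rank-one matrix with entries $\xi^R_e\overline{\xi^R_v}$. Two disjoint end segments of a walk can be joined by $(1+o(1))n^{L-2R-1}$ middle segments. Hence $M_0$ agrees with $(1+o(1))P$, except in entries where $v$ is within distance $2R+1$ of $e$. By Fact~\ref{fact:local}, $\E\|M_0-P\|_F^2=o(n^2)$ for fixed $R$.

Put $h=\lfloor\sqrt{\log n}\rfloor$, and let $\mathcal E$ be the event that every ball of radius $h$ in $G$ contains at most one cycle. If $\mathcal E$ fails, then $G$ has a connected leafless subgraph of cycle rank two with at most $4h+2$ edges. Thus $\Pr(\mathcal E^c)\le h^{O(1)}d^{4h+2}/n=o(1)$. We claim that
\begin{equation}\label{eq:M12}
\E\|M_1\|_F^2+\E\big[\|M_2\|_F^2\mathbf 1_{\mathcal E}\big]\lesssim n^2\big(\lambda^{-R}+o(1)\big).
\end{equation}

Both terms are sums over pairs of walks $(\gamma,\gamma')$ with the same first step and the same last vertex. Suppose that their union $H$ has $m\le2L+1$ edges and cycle rank $\chi$, so that it has $m+1-\chi$ vertices. Given that an edge is present, its weight satisfies $|A|\le1$ and $\E A=\E|A|^2=\eta_1$. Hence $|\E A^i\bar A^j|\le\eta_1$ whenever $i+j\ge1$. Conditioning on $G$, we see that a pair contributes $O(n^2\lambda^{-2L}(\lambda/n)^m)$. Therefore, an isomorphism class of pairs contributes
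\begin{equation}\label{eq:class}
n^2\cdot O\big(n^{1-\chi}\lambda^{m-2L}\big).
\end{equation}

We now count the classes. Only $\gamma_{-1}$ and $\gamma_L$ can be leaves of $H$. Suppressing all other vertices of degree two leaves a multigraph with at most $2\chi+2$ vertices and $3\chi+1$ edges. So there are $L^{O(\chi+1)}$ choices of $H$, and each has at most $2^{3\chi+1}$ self-avoiding paths from $\gamma_{-1}$ to $\gamma_L$. In a graph with at most one cycle, at most two non-backtracking walks have given endpoints and length. Hence, if $H$ can occur on $\mathcal E$, recording every $h$-th position shows that it carries at most $L^{O(L/h)}=n^{o(1)}$ non-backtracking walks of length $L+1$. By~\eqref{eq:class}, the classes with $\chi\ge2$ contribute $n^{1+o(1)}$ in total. Three cases remain.
\begin{itemize}
\item For $M_2$, we must have $\chi=1$. The walk $\gamma$ covers the unique cycle and both possible leaves, so it covers $H$. Thus $m\le L+1$, and these classes contribute $n^{2+o(1)}\lambda^{-L}=o(n^2)$.
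\item For $M_1$ with $\chi=0$, we have $\gamma=\gamma'$. The contribution is $O(n^3\lambda^{-L})=o(n^2)$.
\item For $M_1$ with $\chi=1$, the paths share their first $i+1$ and last $j$ edges and are otherwise disjoint. If $i,j\le R$, averaging over the middle edges of $\gamma$ shows that the term vanishes. The other classes contribute $n^2\sum_{\max\{i,j\}>R}O(\lambda^{-i-j})\lesssim n^2\lambda^{-R}$.
\end{itemize}
This proves~\eqref{eq:M12}.

By Markov's inequality, $\|(M-P)w\|_2/n\to0$ in probability as $n\to\infty$ and then $R\to\infty$. On the other hand, $(Pw)_e=X\xi^R_e$. Given $G$ and $C$, the scalar $X$ is complex normal with variance $\sum_v|\xi^R_v|^2$. By Fact~\ref{fact:local}, the averages of $|\xi^R_v|^2$ and of $|\xi^R_e|^2$ both converge to $\E|\xi^R|^2$, which is at least one and tends to $\mu^{-2}$. Thus $\sqrt n/|X|$ is bounded in probability, uniformly in $R$. Dividing $Mw$ by $|X|$ and normalizing gives the result.
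\end{proof}

We can now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:tree}, which is proved in the next section.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\lambda\le1$, then $q=0$ by Theorem~\ref{thm:tree}, so $\cR^\star=2$. As $\cR_n\le2$, Proposition~\ref{prop:lower} settles this case.

Suppose that $\lambda>1$. Replacing $C_{j\ell}$ by $x_jC_{j\ell}\bar x_\ell$ for some $x\in\T^n$ multiplies each $z^t_j$ by $x_j$, in distribution. The risk of the algorithm therefore does not depend on $z^\star$, and we take $z^\star=\mathbf 1$. Let $z^{t,R}$ be the output when line 7 uses $\mu\xi^R_e$ in place of $b_e$, and call the resulting hints $\Theta^R_e$.

Let $\theta$ attain the minimum in Proposition~\ref{prop:init}. Since $\psi$ is Lipschitz and commutes with rotations, we can couple the hints so that $\Theta_e=e^{i\theta}\Theta^R_e$ outside a set of edges whose expected size is a vanishing fraction of $n$, as $n\to\infty$ and then $R\to\infty$. By the Cauchy--Schwarz inequality and Fact~\ref{fact:local}, the vertices within distance $t$ of this set also form a vanishing fraction. At all other vertices, we can take $z^t_j=e^{i\theta}z^{t,R}_j$.

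By Fact~\ref{fact:local}, $\E\,\Re z^{t,R}_j$ converges to the corresponding quantity on the tree. As $R\to\infty$, the hint at a vertex $v$ of depth $t$ converges in total variation to one with density $1+\beta_\star\Re(\bar\theta z_v)$. With these hints, lines 7--11 compute exactly the posterior $\tilde f_t$ for $\beta=\beta_\star$. It follows that
\[
\liminf_{n\to\infty}\frac1n\E|(z^t)^Hz^\star|\ge\E|m_1(\tilde f_t)|\ge\E|m_1(f_t)|-\big(\E|m_1(f_t-\tilde f_t)|^2\big)^{1/2}.
\]
Theorem~\ref{thm:tree} now gives the bound $\cR^\star+a\rho^t$. Letting $t\to\infty$ and using Proposition~\ref{prop:lower}, we get $\cR_n\to\cR^\star$. Lastly, $\cR^\star\le2-2q\le2/\lambda$ by Theorem~\ref{thm:tree}.
\end{proof}

\section{Convergence Rate of Belief Propagation}
It remains to show that weak hints are eventually as useful as the true phases.

\begin{theorem}\label{thm:tree}
There is an absolute constant $d_0$ such that the following hold for all $d\ge d_0$ and $\sigma>0$. If $\lambda\le1$, then $q=0$. If $\lambda>1$ and $\beta\in(0,1]$, then $q\ge1-1/\lambda$ and
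\[
\E|m_k(f_t)-m_k(\tilde f_t)|^2\le ak^2\rho^t
\]
for all $k,t\ge1$, where $a>0$ and $\rho\in(0,1)$ depend only on $d$, $\sigma$, and $\beta$.
\end{theorem}

The proof has three parts. We first bound from below the information in the coarse data. We then prove contraction separately for large and for bounded $\sigma$.

We interpolate between $\tilde f_{t+1}$ and $f_{t+1}$ as follows. For $s\in[0,1]$, reveal the fine data of each child of the root independently with probability $s$, and the coarse data otherwise. Let $F=F_{t,s}$ be the resulting posterior of $z_o$. Let $\hat g$ equal $g$ with probability $s$ and $\tilde g$ otherwise. By Fact~\ref{fact:bp}, $F\propto\prod_v\hat g_v$. Given $z_o=x$, the $\hat g_v$ form a Poisson process with intensity $d\,\hat g(x)$ times the law of $\hat g$.

\begin{proposition}\label{prop:linear}
Let $\nu_k=d\,\E|m_k(\hat g)|^2=d\eta_k\big(s\E|m_k(f_t)|^2+(1-s)\E|m_k(\tilde f_t)|^2\big)$.
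\begin{enumerate}
\item[(a)] We have $\E|m_k(F)|^2\ge\nu_k/(1+\nu_k)$.
\item[(b)] If $\nu_1\ge1$, then $\E V(F)^2\le4/\nu_1^2$.
\item[(c)] If $\beta>0$ and $d\eta_k>1$, then $\liminf_{t\to\infty}\E|m_k(\tilde f_t)|^2\ge1-1/(d\eta_k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y=\sum_vm_k(\hat g_v)$. Given $z_o$, this is a compound Poisson sum with terms of modulus at most one. By rotation invariance, it has mean $\nu_kz_o^k$ and variance $\nu_k$. Hence
\[
\nu_k^2=|\E[\bar Ym_k(F)]|^2\le(\nu_k^2+\nu_k)\E|m_k(F)|^2,
\]
which is (a). For $k=1$, $V(F)$ is at most the posterior mean of $|z_o-Y/\nu_1|^2$, and $\E|Y-\nu_1z_o|^4\le3\nu_1^2+\nu_1$. This gives (b). If $\beta>0$ and the root has exactly $k$ children, then $\tilde f_1$ is a trigonometric polynomial of degree exactly $k$. Thus $\E|m_k(\tilde f_1)|^2>0$, and (c) follows by iterating (a) with $s=0$.
\end{proof}

In particular, $q\ge1-1/\lambda$ when $\lambda>1$. We turn to large noise, which includes the neighborhood of the threshold $\lambda=1$. There the gain per step is of order $q$, so every error term has to carry a factor of $q$ as well.

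\begin{proposition}\label{prop:weak}
There is an absolute constant $\sigma_0\ge1$ such that the conclusions of Theorem~\ref{thm:tree} hold for all $\sigma\ge\sigma_0$ and all $d>0$.
\end{proposition}
\begin{proof}
All constants in this proof are absolute. Put $\epsilon=1/\sigma\le1$. Then $d\epsilon^2\le2\lambda$ and $\E[\kappa^je^{O(\kappa)}]\lesssim\epsilon^j$ for each fixed $j$. Let
\[
D_k=\E|m_k(f_t-\tilde f_t)|^2,\qquad D=\sup_{k\ge1}D_k/k^2,
\]
and let a superscript $+$ denote the same quantities at time $t+1$. We use the seminorm $\|\varphi\|=\sum_{k\in\mathbb Z}|k||m_k(\varphi)|$. It bounds the Lipschitz constant of $\varphi$, and it bounds $\sup|\varphi|$ when $\int\varphi=0$. Write $g-\tilde g=h_1+h_2$, where $h_1$ contains the frequencies $\pm1$. We have $g,\tilde g\ge e^{-2\kappa}$, and Fact~\ref{fact:bessel} gives
\begin{equation}\label{eq:small}
\begin{gathered}
\|g-1\|+\|\tilde g-1\|\lesssim\kappa e^{O(\kappa)},\\
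\E[\|h_1\|^2\mid\kappa]\lesssim\kappa^2D_1,\qquad \E[\|h_2\|^2\mid\kappa]\lesssim\kappa^4e^{O(\kappa)}D .
\end{gathered}
\end{equation}

\emph{Step 1: A first recursion.} By orthogonality of martingale increments, $D_k^+=\E|m_k(F_{t,1})|^2-\E|m_k(F_{t,0})|^2$. The derivative in $s$ of $\E|m_k(F)|^2$ is $d$ times the effect of changing one additional child from coarse to fine. Using orthogonality again, we obtain
\begin{equation}\label{eq:interp}
D_k^+=d\int_0^1\E\,T_k(F)\,ds,\qquad T_k(F)=Z\Big|\frac{m_k(Fg)}{Z}-\frac{m_k(F\tilde g)}{\tilde Z}\Big|^2=\frac{|N_k|^2}{Z\tilde Z^2}.
\end{equation}
Here $F$ is independent of $(\kappa,g,\tilde g)$, $Z=\int Fg$ is the density of their true joint law, $\tilde Z=\int F\tilde g$, and
\[
N_k=\frac12\iint F(x)F(x')(x^k-x'^k)\big(g(x)\tilde g(x')-g(x')\tilde g(x)\big).
\]
The last factor is unchanged if $g$ is replaced by $g-\tilde g$, so its modulus is $\lesssim e^{O(\kappa)}\|g-\tilde g\||x-x'|$. Hence $|N_k|\lesssim ke^{O(\kappa)}\|g-\tilde g\|V(F)$, and~\eqref{eq:small} yields
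\begin{equation}\label{eq:crude}
D^+\lesssim\lambda(D_1+\epsilon^2D)\sup_s\E V(F)^2 .
\end{equation}
If $\lambda\ge4$ and $\beta>0$, then Proposition~\ref{prop:linear} gives $\nu_1\ge\lambda/2$ for large $t$, and so $D^+\lesssim D/\lambda$. This proves the claim when $\lambda$ exceeds an absolute constant $\lambda_0$.

From now on, assume that $\lambda\le\lambda_0$ and $q>0$. If $\lambda>1$, we take any $\beta>0$. If $\lambda\le1$, we take $\beta=0$. It suffices to show that $D$ decays geometrically. Indeed, in the second case $D_1\ge q$, so we obtain a contradiction and conclude that $q=0$.

Applying~\eqref{eq:crude} with $\beta=0$, for which $\tilde f_t\equiv1$, shows that for small $\epsilon$ and large $t$,
\begin{equation}\label{eq:modes}
\E|m_k(f_t)|^2\lesssim k^2q\quad\mbox{for all }k\ge1.
\end{equation}
By Jensen's inequality, $\tilde f_t$ satisfies the same bound for every $\beta$. Mutual information is subadditive over conditionally independent observations. Together with Pinsker's inequality, this gives
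\begin{equation}\label{eq:ent}
\frac12\E\|F-1\|_{L^1}^2\le\E\int F\log F\le d\,\E\int\hat g\log\hat g\le d\,\E\int(\hat g-1)^2\lesssim\lambda q .
\end{equation}

\emph{Step 2: The leading term.} Let $N^\circ$ be defined as $N_1$, with the last factor replaced by $h_1(x)-h_1(x')$. Put $\Delta=m_1(f_t-\tilde f_t)$ and $U(F)=m_2(F)-m_1(F)^2$. Then $N^\circ=a_1(\kappa)(\Delta V(F)+\bar\Delta U(F))$. Since $\E\Delta^2=0$ by rotation invariance,
\[
d\,\E|N^\circ|^2=\lambda D_1\E\big[V(F)^2+|U(F)|^2\big].
\]
The kernel defining $N^\circ$ is $O(n_0)$, where $n_0=\|h_1\|$. The kernel defining $N_1-N^\circ$ is $O(n_1)$, where $n_1=\|h_2\|+\|g-\tilde g\|\|\tilde g-1\|$. For $\tau\in[0,1]$, let $J(\tau)$ be the value at the density $1+\tau(F-1)$ of
\[
T_1-|N^\circ|^2=|N_1|^2\Big(\frac1{Z\tilde Z^2}-1\Big)+2\Re\big(\overline{N^\circ}(N_1-N^\circ)\big)+|N_1-N^\circ|^2 .
\]
At the uniform density, both $T_1$ and $|N^\circ|^2$ equal $a_1^2|\Delta|^2$, so $J(0)=0$. Also $\E J'(0)=0$, because $J'(0)$ is linear in $F-1$ and $\E F\equiv1$. The quantities $Z-1$ and $\tilde Z-1$ are linear in the density, with kernels $g-1$ and $\tilde g-1$, while $N^\circ$ and $N_1$ are quadratic. Each derivative in $\tau$ therefore produces a factor $\|F-1\|_{L^1}$, and
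\[
|J''(\tau)|\lesssim\|F-1\|_{L^1}^2\,e^{O(\kappa)}\big(\kappa(n_0+n_1)^2+n_0n_1+n_1^2\big).
\]
By independence,~\eqref{eq:small}, and~\eqref{eq:ent}, we get $|\E J(1)|\lesssim\lambda q\epsilon^3D$. Substituting into~\eqref{eq:interp} gives
\begin{equation}\label{eq:fine}
D_1^+\le\lambda D_1\int_0^1\E\big[V(F)^2+|U(F)|^2\big]ds+O(\epsilon\lambda^2q)D .
\end{equation}

\emph{Step 3: Comparison with a von Mises density.} Define $\Gamma=\frac12|m_1|^2V-|U|^2$, so that
\begin{equation}\label{eq:gamma}
V^2+|U|^2=V-\tfrac12|m_1|^2V-\Gamma .
\end{equation}
Every density satisfies $|U|\le V$. By Fact~\ref{fact:bessel}, a rotated von Mises density also satisfies $|U|\le|m_1|^2/2$, and hence $\Gamma\ge0$.

Let $\ell_v$ be the part of $\hat g_v$ with frequencies $\pm1$, and put $r_v=\log\hat g_v-\ell_v$. Define $\ell$ and $r$ from $\hat g$ in the same way. Then $F^\circ\propto\exp(\sum_v\ell_v)$ is a rotated von Mises density. Tilting a density by $e^\varphi$ moves it in $L^1$ by at most the oscillation of $\varphi$. Thus $\|F-F^\circ\|_{L^1}\lesssim\|\sum_v\partial r_v\|_{L^2}$, where $\partial$ is the angular derivative. From
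\[
\partial r=\partial(\hat g-\ell)/\hat g+(1/\hat g-1)\partial\ell
\]
and~\eqref{eq:modes}, we get $\E[\sup|\partial r|^2\mid\kappa]\lesssim\kappa^4e^{O(\kappa)}q$. Similarly, $\E[(\hat g(1)-1)^2\mid\kappa]\lesssim\kappa^2e^{O(\kappa)}q$. Rotation invariance gives $\E\,\partial r=0$. Conditioning on $z_o=1$, we compute
\[
\E\Big\|\sum_v\partial r_v\Big\|_{L^2}^2=d\,\E\big[\hat g(1)\|\partial r\|_{L^2}^2\big]+d^2\big\|\E[(\hat g(1)-1)\partial r]\big\|_{L^2}^2\lesssim d\epsilon^4q+d^2\epsilon^6q^2 ,
\]
which is $O(\epsilon^2\lambda q)$. Now $\Gamma$ is a polynomial in $m_1$, $m_2$, and their conjugates with no constant or linear terms. Hence
\[
|\Gamma(F)-\Gamma(F^\circ)|\lesssim\|F-F^\circ\|_{L^1}\big(\|F-1\|_{L^1}+\|F-F^\circ\|_{L^1}\big).
\]
Using~\eqref{eq:ent} and $\Gamma(F^\circ)\ge0$, we conclude that $\E\Gamma(F)\ge-O(\epsilon\lambda q)$.

\emph{Step 4: Contraction.} We bound the other two terms in~\eqref{eq:gamma}. First, $\lambda\E V(F)\le1+o(1)$ as $t\to\infty$, uniformly in $s$. This is trivial for $\lambda\le1$. For $\lambda>1$, Proposition~\ref{prop:linear} gives $\E V(F)\le1/(1+\nu_1)$ and $\nu_1\ge\lambda-1-o(1)$.

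Second, Proposition~\ref{prop:linear}(a) gives $\E|m_1(F)|^2\ge s\lambda q/(1+\lambda_0)$. The variational formula for entropy gives $\int F\log F\ge\tau|m_1(F)|-\log I_0(\tau)$ for every $\tau>0$. Since $\tau-\log I_0(\tau)\to\infty$, the entropy tends to infinity as $V(F)\to0$. By~\eqref{eq:ent} and Markov's inequality, there is an absolute $\delta>0$ with $\Pr(V(F)<\delta)\le\lambda q/(4+4\lambda_0)$. Consequently,
\[
\int_0^1\E\big[|m_1(F)|^2V(F)\big]ds\ge\frac{\delta\lambda q}{4+4\lambda_0}.
\]
Combining these bounds with~\eqref{eq:crude},~\eqref{eq:fine}, and~\eqref{eq:gamma}, we find that for small $\epsilon$ and large $t$,
\[
D_1^+\le(1-\vartheta)D_1+c_1\epsilon\vartheta D,\qquad D^+\le c_1(D_1+\epsilon^2D),
\]
where $\vartheta=c\lambda^2q\in(0,1)$ and $c_1$ is absolute. If $2c_1^2\epsilon+c_1\epsilon^2\le1/2$, then $D_1+\vartheta D/(2c_1)$ shrinks by the factor $1-\vartheta/2$ in each step. None of the conditions on $\epsilon$ depends on $q$, so the proof is complete.
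\end{proof}

The factors $e^{O(\kappa)}$ make the preceding argument useless as $\sigma\to0$, so we need another measure of distance. For the rest of this section, we identify $\T$ with the angles modulo $2\pi$ and let $|r|\le\pi$ be the distance from $r$ to $0$. For a smooth positive density $f$ and a smooth real function $\varphi$, put $u=\varphi/f$ and define
\begin{gather*}
B_r(f)=\int\sqrt{f(x)f(x+r)}\,dx,\\
H_r(f,\varphi)=\int\sqrt{f(x)f(x+r)}\,\big(u(x)-u(x+r)\big)^2dx .
\end{gather*}
The Bhattacharyya coefficient $B_r$ takes values in $[0,1]$. Its second derivative in the direction $\varphi$ is $-H_r(f,\varphi)/4$. The next result shows how this curvature passes through a noisy edge.

\begin{proposition}\label{prop:curv}
If $\partial^2\log f\ge-\Lambda$ for some $\Lambda\ge0$, then
\[
H_r(K_\kappa*f,K_\kappa*\varphi)\lesssim\sqrt{1+\Lambda+\kappa}\int\min\{1,\kappa^2|r|^2|r'|^2\}\,e^{-c\kappa|r-r'|^2}H_{r'}(f,\varphi)\,dr' ,
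\]
with absolute constants.
\end{proposition}
\begin{proof}
Write $K=K_\kappa$, $g=K*f$, $\hat u=(K*\varphi)/g$, $x'=x+r$, and $y'=y+r'$. Put $P=K(x-y)K(x'-y')$ and $P'=K(x-y')K(x'-y)$. Symmetrizing in $y$ and $y'$ gives
\[
g(x)g(x')\big(\hat u(x)-\hat u(x')\big)=\frac12\iint f(y)f(y')\big(u(y)-u(y')\big)(P-P')\,dy\,dy' .
\]
Since $\log(P/P')=\kappa\Re[(e^{ix}-e^{ix'})(e^{-iy}-e^{-iy'})]$, we have $|P-P'|\le\min\{1,\kappa|r||r'|\}(P+P')$. The terms $P$ and $P'$ contribute equally to the resulting bound. We apply the Cauchy--Schwarz inequality under the probability density $f(y)f(y')P/(g(x)g(x'))$ to get
\[
\big(\hat u(x)-\hat u(x')\big)^2\le\iint\frac{f(y)f(y')P}{g(x)g(x')}\big(u(y)-u(y')\big)^2\min\{1,\kappa^2|r|^2|r'|^2\}\,dy\,dy' .
\]
If $p>0$ and $\partial^2\log p\ge-M$ with $M\ge0$, then Taylor's formula at a maximizer of $p$ shows that
\begin{equation}\label{eq:peak}
\sup p\lesssim\sqrt{1+M}\int p .
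\end{equation}
Taking $p(y)=f(y)K(x-y)$ gives $f(y)K(x-y)\lesssim\sqrt{1+\Lambda+\kappa}\,g(x)$. Hence
\[
\frac{f(y)f(y')P}{\sqrt{g(x)g(x')}}\lesssim\sqrt{1+\Lambda+\kappa}\,\sqrt{f(y)f(y')P}.
\]
It remains to integrate over $x$. We have
\[
\int\sqrt P\,dx=\frac{I_0\big(\kappa\cos(|r-r'|/2)\big)}{I_0(\kappa)}\lesssim e^{-c\kappa|r-r'|^2}.
\]
This is trivial for $\kappa\le1$. For $\kappa>1$, it holds because $(\log I_0)'=a_1$ is positive and increasing.
\end{proof}

\begin{proposition}\label{prop:strong}
For every $\sigma_0\ge1$, there is a $d_0$ such that the conclusions of Theorem~\ref{thm:tree} hold for all $d\ge d_0$ and $\sigma\le\sigma_0$.
\end{proposition}
\begin{proof}
Constants in this proof depend only on $\sigma_0$. By Fact~\ref{fact:bessel}, $\lambda>1$ when $d_0$ is large. Let $\omega(r)=\min\{1,|r|^2/\sigma^2\}$.

\emph{Step 1: The coarse data resolve angles of order $\sigma$.} We claim that for large $t$,
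\begin{equation}\label{eq:resolve}
1-\E B_r(\tilde g)\ge c\,\omega(r)\quad\mbox{for all }r.
\end{equation}
Let $k_0=\max\{1,\lfloor1/(2\sigma)\rfloor\}$. For $k\le k_0$, Fact~\ref{fact:bessel} gives $\eta_k\ge c$. Proposition~\ref{prop:linear}(c) then gives $\E|m_k(\tilde g)|^2\ge c$ for large $d$ and $t$.

Consider the two laws of the coarse data of one child, including its edge, given that the root has angle $0$ or $r$. Their Bhattacharyya coefficient is $\E B_r(\tilde g)$, so their squared $L^1$ distance is at most $8(1-\E B_r(\tilde g))$. The statistic $m_k(\tilde g)$ has modulus at most one, and its means under these laws differ by $|e^{ikr}-1|\,\E|m_k(\tilde g)|^2$. Choosing $k=\min\{k_0,\lfloor\pi/|r|\rfloor\}$ proves~\eqref{eq:resolve}.

\emph{Step 2: Passing through an edge.} For $t\ge1$, let $\Lambda=\sum_v\kappa_{ov}$, where $v$ ranges over the children of the root. Define
\[
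\delta_t(r)=\E\Big[\sqrt{1+\sigma^2\Lambda}\,\big(B_r(\tilde f_t)-B_r(f_t)\big)\Big].
\]
Put $\varphi=f_t-\tilde f_t$ and $f^\tau=\tilde f_t+\tau\varphi$. Lower bounds on $\partial^2\log$ are preserved under mixtures and add under products. Since $\partial^2\log K_\kappa\ge-\kappa$, we get $\partial^2\log f^\tau\ge-\Lambda$ for $\tau\in[0,1]$. The coarse data determine $\Lambda$ and $\tilde f_t$, and $\varphi$ has conditional mean zero given them. The linear term in Taylor's formula therefore drops out:
\begin{equation}\label{eq:taylor}
\delta_t(r)=\frac14\E\Big[\sqrt{1+\sigma^2\Lambda}\int_0^1(1-\tau)H_r(f^\tau,\varphi)\,d\tau\Big]\ge0 .
\end{equation}
Let $b_\kappa(r)=\E[B_r(g)\mid\kappa]$ and $\tilde b_\kappa(r)=\E[B_r(\tilde g)\mid\kappa]$. In the same way, $\tilde b_\kappa(r)-b_\kappa(r)$ equals the right side of~\eqref{eq:taylor} with the square root omitted and $H_r(K_\kappa*f^\tau,K_\kappa*\varphi)$ in place of $H_r(f^\tau,\varphi)$. To apply Proposition~\ref{prop:curv}, we note that
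\[
\min\{1,\kappa^2|r|^2|r'|^2\}\,e^{-c\kappa|r-r'|^2/2}\lesssim(1+\sigma^2\kappa)^2\omega(r)\omega(r').
\]
This is clear if $|r|$ and $|r'|$ are both at most $2\sigma$ or both at least $\sigma$. Otherwise, say $|r|<\sigma$ and $|r'|>2\sigma$. Then $|r-r'|\ge|r'|/2$, and the left side is $O(\kappa|r|^2)$, as required. Since $1+\Lambda+\kappa\lesssim\sigma^{-2}(1+\sigma^2\Lambda)(1+\sigma^2\kappa)$, we obtain
\begin{equation}\label{eq:edge}
0\le\tilde b_\kappa(r)-b_\kappa(r)\lesssim\frac{(1+\sigma^2\kappa)^{5/2}}{\sigma}\,\omega(r)\int e^{-c\kappa|r-r'|^2}\omega(r')\delta_t(r')\,dr' .
\end{equation}

\emph{Step 3: Combining the children.} Given the $\kappa_{ov}$, the joint law of the $g_v$ has density $\int\prod_vg_v$ relative to the product law. The functional $B_r$ is homogeneous of degree one, so this density cancels the normalization of $f_{t+1}$. By rotation invariance, the conditional mean of $B_r(f_{t+1})$ is thus $\prod_vb_{\kappa_{ov}}(r)$, and likewise for $\tilde f_{t+1}$.

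If $0\le b_v\le\tilde b_v$, then $\prod_v\tilde b_v-\prod_vb_v\le\sum_v(\tilde b_v-b_v)\prod_{v'\ne v}\tilde b_{v'}$. The Mecke formula for Poisson processes now gives
\[
\delta_{t+1}(r)\le d\,\E\Big[\sqrt{1+\sigma^2\kappa}\,\big(\tilde b_\kappa(r)-b_\kappa(r)\big)\Big]\cdot\E\Big[\sqrt{1+\sigma^2\Lambda}\prod_v\tilde b_{\kappa_{ov}}(r)\Big].
\]
We have $\E(1+\sigma^2\Lambda)\lesssim d$ and $\E\prod_v\tilde b_{\kappa_{ov}}(r)=\exp(-d(1-\E B_r(\tilde g)))$. By the Cauchy--Schwarz inequality and~\eqref{eq:resolve}, the last factor is $\lesssim\sqrt d\,e^{-cd\omega(r)}$. Together with~\eqref{eq:edge}, this yields
\[
\omega(r)\delta_{t+1}(r)\lesssim d^{3/2}\omega(r)^2e^{-cd\omega(r)}\int Q(r-r')\,\omega(r')\delta_t(r')\,dr',
\]
where $Q(r)=\sigma^{-1}\E[(1+\sigma^2\kappa)^3e^{-c\kappa|r|^2}]$. Recall that $\sigma^2\kappa=2|1+\sigma W|$. The density of $1+\sigma W$ on the disk of radius $1/2$ around the origin is bounded uniformly in $\sigma$. Hence
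\[
\int Q\lesssim\E\big[(1+\sigma^2\kappa)^3(\sigma^2\kappa)^{-1/2}\big]\lesssim1 .
\]
Since $\omega^2e^{-cd\omega}\lesssim d^{-2}$, we conclude that $\int\omega\delta_{t+1}\lesssim d^{-1/2}\int\omega\delta_t$ for large $t$. Thus $\int\omega\delta_t$ decays geometrically once $d_0$ is large.

\emph{Step 4: Return to the Fourier coefficients.} Put $u=\varphi/f^\tau$. As $\int\varphi=0$, we have
\[
m_k(\varphi)=\frac12\iint f^\tau(y)f^\tau(y')\big(u(y)-u(y')\big)\big(e^{iky}-e^{iky'}\big).
\]
The Cauchy--Schwarz inequality and~\eqref{eq:peak} give
\[
|m_k(\varphi)|^2\lesssim k^2\sqrt{1+\Lambda}\int|r|^2H_r(f^\tau,\varphi)\,dr .
\]
We multiply by $1-\tau$, integrate over $\tau$, and use~\eqref{eq:taylor}. This gives $\E|m_k(f_t-\tilde f_t)|^2\lesssim k^2\sigma^{-1}\int\omega\delta_t$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Take $\sigma_0$ from Proposition~\ref{prop:weak}, and then take $d_0$ from Proposition~\ref{prop:strong}.
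\end{proof}

\section{Conclusion}
We determined the limiting minimax risk of phase synchronization on Erd\H{o}s--R\'enyi graphs of any fixed average degree $d\ge d_0$, at every noise level. We also showed that a nearly linear-time method approaches this risk at a linear rate. The constant $d_0$ is not explicit, and it is needed only in Proposition~\ref{prop:strong}. In particular, Theorem~\ref{thm:main} holds for every $d$ when $\sigma\ge\sigma_0$. Whether Theorem~\ref{thm:tree} also holds when both $d<d_0$ and $\sigma<\sigma_0$ remains open. By Section 3, a positive answer would extend Theorem~\ref{thm:main} to all degrees.

\end{document}
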